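\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\def\C{\mathbb{C}}\def\Z{\mathbb{Z}}\def\Wy{\mathbb{A}}
\def\cA{{\cal A}}\def\cB{{\cal B}}\def\cO{{\cal O}}
\def\fg{\mathfrak{g}}\def\fn{\mathfrak{n}}\def\fs{\mathfrak{s}}
\def\fd{\mathfrak{d}}\def\ft{\mathfrak{t}}\def\fr{\mathfrak{r}}
\def\fq{\mathfrak{q}}\def\fl{\mathfrak{l}}
\def\ad{\operatorname{ad}}\def\gr{\operatorname{gr}}
\def\dv{\operatorname{div}}\def\rk{\operatorname{rank}}
\def\ptl{\partial}\def\ot{\otimes}\def\wt{\widetilde}\def\wh{\widehat}
\def\qed{\hfill$\blacksquare$\par\medskip}
\def\pf{\par\noindent{\it Proof.} }
\newcommand{\stm}[2]{\par\medskip\noindent{\bf #1.} {\it #2}\par\medskip}
\begin{document}

\noindent{\large\bf Classification of simple Lie algebras with a finite-dimensional socle under locally-finite derivations}
\begin{center}
Claude\\
Autonomous unpublished manuscript
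\end{center}

\medskip\noindent{\small{\bf Abstract.} We classify the simple complex Lie algebras on which some finite-dimensional Lie algebra of locally finite derivations acts with finite-dimensional socle. No grading, topology, locality axiom or associative product is assumed. The infinite-dimensional ones form seven series: the four polynomial series of Cartan type, a twisted special series, a twisted Hamiltonian series, and the matrix algebras over Weyl algebras modulo scalars. In particular, this determines the simple Lie algebras defined by translation-invariant brackets, of finite or infinite order, on vector-valued polynomials.}

\medskip\noindent{\it Mathematics Subject Classification (2020): 17B65, 17B40, 17B63, 17B66}

\section{Introduction}

A derivation of a Lie algebra $L$ is {\it locally finite} if every element of $L$ lies in a finite-dimensional stable subspace. It is {\it locally nilpotent} if every element is killed by one of its powers. If $\fg$ is a Lie algebra of derivations of $L$, the {\it $\fg$-socle} of $L$ is the sum of the simple $\fg$-submodules. When $\fg$ is finite dimensional and consists of locally nilpotent derivations, the socle is the fixed subalgebra $L^\fg$. Our ground field is $\C$.

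The basic example is the Poisson algebra $P_n=\C[p_1,q_1,\dots,p_n,q_n]$ with
\begin{equation}
\{f,g\}=\sum_{i=1}^n(f_{p_i}g_{q_i}-f_{q_i}g_{p_i}).
\end{equation}
The partial derivatives are locally nilpotent derivations of the Hamiltonian Lie algebra $H_{2n}=P_n/\C$, and their fixed subalgebra has dimension $2n$. The other polynomial Lie algebras of Cartan type, $W_n$, $S_n$ and $K_{2n+1}$, have similar derivations.

The classical characterizations of these algebras start from an additional structure. Cartan and Guillemin [C, G] use a subalgebra of finite codimension and a linearly compact topology. Kac and Mathieu [K, M1] use a $\Z$-grading of finite growth. Many simple Lie algebras come without such a grading. Xu [X] built nongraded algebras of all four Cartan types from commutative algebras with locally finite derivations, and Su and Zhao [SZ] built simple algebras of Weyl type. The commutative algebras in question were classified in [SXZ]. Su [S] showed, for a large family of Xu's Hamiltonian algebras, that the Lie algebra determines the Poisson algebra. In all this work the associative algebra is given in advance. We ask the converse question: does a simple Lie algebra with enough locally finite derivations have to come from such a construction?

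The closest earlier answer is due to Bakalov, D'Andrea and Kac [BDK], who classified the finite simple Lie pseudoalgebras. These describe invariant brackets given by bidifferential operators of {\it finite} order. First order brackets in one variable had been treated in [BN, Z2]. For scalar brackets of infinite order, uniqueness of the Moyal bracket was studied in [A, F]. In another direction, Mathieu [M2] recently classified nongraded simple Lie algebras of linear growth, assuming a filtration whose graded algebra is Noetherian and eventually multiplicity free. Our result needs no bound on order, multiplicity or growth. Let $\Wy_n$ be the $n$th Weyl algebra.

\stm{Main Theorem}{Let $L$ be an infinite-dimensional simple Lie algebra over $\C$. There is a finite-dimensional Lie algebra $\fg$ of locally finite derivations of $L$ with finite-dimensional $\fg$-socle if and only if $L$ is isomorphic to one of the following:
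\begin{itemize}
\item[(1)] $W_n\ (n\ge1)$, \ $S_n\ (n\ge3)$, \ $H_{2n}\ (n\ge1)$, \ $K_{2n+1}\ (n\ge1)$;
\item[(2)] the twisted special algebra $\wt S_{n+1}\ (n\ge2)$ or the twisted Hamiltonian algebra $\wt H_{2n+2}\ (n\ge0)$, both defined in (2.3);
\item[(3)] $M_r(\Wy_n)/\C\ (r,n\ge1)$, with the commutator bracket.
\end{itemize}}

So the hypothesis, which mentions only the Lie structure, forces a commutative, Poisson or associative product to exist. It also leaves no continuous parameters. We record two special cases.

\stm{Corollary 1.1}{Give $\C[x_1,\dots,x_d]\ot\C^r$ any Lie bracket for which the partial derivatives are derivations. Let $M$ be a subalgebra and $N$ an ideal of $M$, both stable under the partial derivatives. If $M/N$ is simple, then it is finite dimensional or occurs in the Main Theorem.}

\stm{Corollary 1.2}{The Witt algebra $W_1$ is the only infinite-dimensional simple Lie algebra having a locally nilpotent derivation with finite-dimensional kernel.}

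The hypothesis allows only finitely many weights in the socle. The theorem therefore does not characterize the members of Xu's families that involve a nontrivial group algebra.

The derivations define a filtration of $L$, but its graded algebra may be abelian, as it is for $W_n$. The main step is to improve this filtration by maximizing a volume, after which the graded algebra has no invariant abelian ideal. This is similar in spirit to Langton's semistable reduction [L], and to the removal of a finite-dimensional ideal by a change of filtration in [M2]. The Cartan--Guillemin theorem then gives the leading term of the bracket, and we recover the lower terms by introducing coordinates.

Section 2 presents the algebras and reduces the theorem to locally nilpotent derivations. The filtration is constructed in Section 3, and its leading term is described in Section 4. Sections 5--7 identify $L$ for each possible leading term.

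\section{Normalized Forms}

Here $W_n$ is the Lie algebra of polynomial vector fields on $\C^n$, and $S_n$ is the subalgebra of fields of divergence zero. Let $Z$ be a unital commutative associative algebra with a locally nilpotent derivation $\lambda$. For $n\ge2$, let $W_n(Z,\lambda)$ be the space $W_n\ot Z$ with the bracket
\begin{equation}
[\xi\ot a,\eta\ot b]=[\xi,\eta]\ot ab+(\dv\xi)\eta\ot a*b-(\dv\eta)\xi\ot b*a,
\end{equation}
where $a*b=((1-\lambda)^{-1}a)\,\lambda(b)$. For $n\ge0$, let $K_{2n+1}(Z,\lambda)$ be $P_n[t]\ot Z$ with the bracket
\begin{equation}
[f,g]=\{f,g\}+(2f-Ef-\lambda f)g_t-f_t(2g-Eg-\lambda g),
\end{equation}
where $E=\sum_i(p_i\ptl_{p_i}+q_i\ptl_{q_i})$. For $Z=\C$ these are $W_n$ and the contact algebra $K_{2n+1}$, and $K_1\cong W_1$. Put
\begin{equation}
\wt S_{n+1}=W_n(\C[y],\ptl_y),\qquad \wt H_{2n+2}=K_{2n+1}(\C[y],\ptl_y).
\end{equation}

The map $\xi\ot a\mapsto a\xi+(\dv\xi)((1-\ptl_y)^{-1}a)\ptl_y$ identifies $\wt S_{n+1}$ with the Lie algebra of polynomial vector fields preserving $e^{-y}dx_1\cdots dx_ndy$. The map
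$$f\mapsto e^{2s}f(e^{-s}p,e^{-s}q,e^{-2s}u,-s)$$
embeds $\wt H_{2n+2}$ in the Poisson algebra $P_n\ot\C[e^{\pm s},s,u]$ with $\{s,u\}=1$. This is one of the nongraded algebras of [X, S].

\stm{Lemma 2.1}{(1) The algebras listed in the Main Theorem are simple and satisfy its hypothesis.

(2) If $W_n(Z,\lambda)$ or $K_{2n+1}(Z,\lambda)$ is simple and all units of $Z$ are scalars, then $(Z,\lambda)$ is isomorphic to $(\C,0)$ or $(\C[y],\ptl_y)$.}

\pf (1) For the algebras (2.2), let $\fg$ be spanned by $\ad p_i,\ad q_i,\ad1$ and $\lambda$. In all other cases let $\fg$ be spanned by the partial derivatives. Simplicity is classical for the Cartan series, and is Herstein's theorem [H] for $M_r(\Wy_n)/\C$, since $M_r(\Wy_n)$ is spanned by commutators.

A nonzero ideal of $\wt H_{2n+2}$ contains a nonzero element commuting with $p_i,q_i,1$, that is, some $g(y)$. As $[t,g]=g'-2g$, it contains $1$, and $\ad1=2\ptl_t$ is onto. In the same way, using the Euler field in place of $t$, a nonzero ideal of $\wt S_{n+1}$ contains a nonzero constant field, whose adjoint action is onto.

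(2) A $\lambda$-stable ideal of $Z$ gives a Lie ideal. Hence every nonzero element of $\ker\lambda$ is a unit, and $\ker\lambda=\C$. If $\lambda\ne0$, there is $y$ with $\lambda y=1$, and then $Z=\C[y]$. \qed

\stm{Lemma 2.2}{If $L$ satisfies the hypothesis of the Main Theorem, then it has a finite-dimensional Lie algebra $\fn$ of locally nilpotent derivations with $\dim L^\fn<\infty$.}

\pf By the PBW theorem, $L$ is a union of finite-dimensional $\fg$-modules. Let $\fg=\fl\ltimes\fr$ be a Levi decomposition, and let $\fq$ be a Cartan subalgebra of $\fr^\fl$. Then $\fr=[\fg,\fr]+\fq$. The semisimple part $x_s$ of $x\in\fq$ acts on each generalized weight space of $\fq$ by its weight. So $x_s$ is linear in $x$, commutes with $\fl+\fq$, and normalizes $[\fg,\fr]$. Hence
$$\fn=[\fg,\fr]+\{x-x_s\mid x\in\fq\}$$
is a solvable Lie algebra of derivations normalized by $\fg$. By Lie's theorem its elements are locally nilpotent. The $\fg$-module $L^\fn$ is semisimple, so it lies in the socle. \qed

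From now on $L$ is infinite dimensional and simple, and $\fn$ is as in Lemma 2.2. It is nilpotent by Engel's theorem.

\section{A Maximal Filtration}

Put $L_j=\{a\in L\mid\fn^{j+1}a=0\}$, and $L_j=0$ for $j<0$. These spaces are finite dimensional, they exhaust $L$, and $[L_i,L_j]\subset L_{i+j}$.

Let $\fn^+$ be the subalgebra of $\fn\ot\C[\tau]$ generated by $\fn\ot\tau$, with $\deg\tau=-1$. It is finite dimensional. Let $-a_1,\dots,-a_N$ be the degrees of a homogeneous basis. It acts on $Q=\bigoplus_jL_j/L_{j-1}$, whose graded dual is generated over the Noetherian ring $U(\fn^+)$ by $L_0^*$.

The graded modules $M$ in this section are obtained from $Q$ by finitely many shifts, extensions and subquotients. So they satisfy the descending chain condition, and their Hilbert series lie in $\Z[u^{\pm1}]/\prod_i(1-u^{a_i})$. Let $d\ge1$ be the order of the pole at $u=1$ of the series of $Q$, and let $\epsilon=1/(d!\prod_ia_i)$. Then
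\begin{equation}
\dim M_{\le T}=e(M)T^d+O(T^{d-1}),\qquad e(M)\in\epsilon\Z .
\end{equation}
The number $e$ is additive, and $e(Q)>0$. Call a nonnegative function $r$ on $\frac1m\Z$ {\it negligible} if $\sum_{s\le T}r(s)=o(T^d)$.

A {\it filtration with denominator $m$} will mean an increasing family of subspaces $F_s\subset L$, $s\in\frac1m\Z$, such that
\begin{equation}
\fn F_s\subset F_{s-1},\qquad L_j\subset F_j\quad(j\in\Z).
\end{equation}
Real indices are rounded down. The filtration is {\it tame} if there is $c$ with $F_j\subset L_{j+c}$ for all $j$. It is a {\it Lie filtration} if $[F_s,F_t]\subset F_{s+t}$.

\stm{Lemma 3.1}{(1) For $0\ne b\in L_0$ there is $c$ such that the function $j\mapsto\rk(\ad b:L_j\to L/L_{j-c})$ is not negligible.

(2) There is a constant $c_0$ such that every Lie filtration with $L_0\not\subset\bigcap_sF_s$ satisfies $F_j\subset L_{j+c_0}$ for all $j$.}

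\pf (1) Call an $\fn$-submodule $A\subset L$ {\it full} if $e(Q/\gr A)=0$, that is, if $\dim L_j/(A\cap L_j)=o(j^d)$. Full submodules are nonzero and are closed under finite intersections. By the chain condition there is a smallest one, say $A$.

Suppose $[L_{i-1},A]\subset A$, and let $a\in L_i$. Then $\{x\in A\mid[a,x]\in A\}$ is a submodule. Its intersection with $L_j$ has codimension at most $\dim L_{i+j}/(A\cap L_{i+j})$ in $A\cap L_j$. So it is full, and equals $A$. By induction $A$ is an ideal, whence $A=L$.

The centralizer $C$ of $b$ is a proper submodule, so $e(Q/\gr C)>0$. Let $Q^{(c)}_j$ be the image in $Q_j$ of $\{x\in L_j\mid[b,x]\in L_{j-c}\}$. The submodules $Q^{(c)}$ decrease and have intersection $\gr C$. Hence $Q^{(c)}=\gr C$ for some $c$. The rank in question is at least $\dim Q_j/Q^{(c)}_j$.

(2) Choose $i$ with $L_0\subset[L_i,L_i]$. The sets
$$Y_k=\Big\{b\in L_0\setminus\{0\}\ \Big|\ L_i\subset\sum_{r\le k}(\ad L_k)^rb\Big\}$$
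are constructible and increasing. They cover $L_0\setminus\{0\}$ because $L$ is simple. Since $\C$ is uncountable, some $Y_k$ is all of $L_0\setminus\{0\}$.

Suppose $F_{-s}\ne0$ with $s>2k^2$. Being $\fn$-stable, $F_{-s}$ contains a nonzero element of $L_0$. Then $L_i\subset F_{k^2-s}$ and $L_0\subset F_{2k^2-2s}$. Repeating this with $2s-2k^2$ in place of $s$, we get $L_0\subset\bigcap_sF_s$, a contradiction. So $F_{-2k^2-1}=0$, and (3.2) gives the claim. \qed

For a tame filtration $F$ with denominator $m$, and $t\in\frac1m\Z$, define
\begin{equation}
F^\sharp_t=\{a\in L\mid s\mapsto\rk(\ad a:F_s\to L/F_{s+t})\mbox{ is negligible}\}.
\end{equation}
These ranks are subadditive for sums and for compositions of operators. Since $\ad[a,b]=[\ad a,\ad b]$ and $\ad(\ptl a)=[\ptl,\ad a]$, we get $[F^\sharp_s,F^\sharp_t]\subset F^\sharp_{s+t}$ and $\fn F^\sharp_t\subset F^\sharp_{t-1}$. By Lemma 3.1(1), $L_0\not\subset\bigcap_tF^\sharp_t$. So Lemma 3.1(2) shows:
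\begin{equation}
\mbox{if $F\subset F^\sharp$, then $F^\sharp$ is a tame Lie filtration with denominator $m$.}
\end{equation}

\stm{Proposition 3.2}{There is a tame Lie filtration $F$ such that $G=\gr_FL$ has no nonzero abelian graded ideal stable under $\fn^+$.}

\pf For tame $F$ put
\begin{equation}
\varphi_F(\theta)=e\Big(\bigoplus_{j\in\Z}F_{\theta+j}/L_j\Big)\quad(0\le\theta\le1),\qquad \mu(F)=\int_0^1\varphi_F(\theta)\,d\theta .
\end{equation}
The step function $\varphi_F$ is nondecreasing with values in $\epsilon\Z$, and $\varphi_F(1)-\varphi_F(0)=e(Q)$. If $F$ has denominator $m$, then $\mu(F)\in\frac\epsilon m\Z$. By Lemma 3.1(2), $\mu$ is bounded on the tame Lie filtrations.

{\bf Claim.} $\mu$ attains a maximum on the set of tame Lie filtrations, all denominators being allowed.

Let $F$ be one of them. Put $\theta_0=0$, and let $\theta_1<\dots<\theta_\ell$ be the jumps of $\varphi_F$ in $(0,1)$, of sizes $e_1,\dots,e_\ell$. Then $\ell\le e(Q)/\epsilon$. Consider the polytope of all $(w_0,\dots,w_\ell)$ with $0=w_0\le w_1\le\dots\le w_\ell\le1$ and
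\begin{equation}
w_k+n\le w_i+w_j\quad\mbox{whenever}\quad\theta_k+n\le\theta_i+\theta_j,\ \ n\in\{0,1\}.
\end{equation}
It contains $(\theta_0,\dots,\theta_\ell)$. Choose a vertex $w$ minimizing $\sum_ie_iw_i$. Only finitely many polytopes can occur, so the coordinates of $w$ lie in $\frac1{m_0}\Z$ for some $m_0$ independent of $F$. The spaces
$$F'_s=\sum_{w_i+r\le s,\ r\in\Z}F_{\theta_i+r}$$
form a tame filtration with denominator $m_0$, and
$$\mu(F')=\mu(F)+\sum_ie_i(\theta_i-w_i)\ge\mu(F).$$

Given $i,j$, let $\theta_k+n$ be the largest number of this form not exceeding $\theta_i+\theta_j$. Fix $r\in\Z$. We have $[F_{\theta_i+r},F_{\theta_j+r'}]\subset F_{\theta_i+\theta_j+r+r'}$. The subspace $F_{\theta_k+n+r+r'}$ of the right side has negligible codimension as a function of $r'$, and by (3.6) it lies in $F'_{w_i+w_j+r+r'}$. Thus $F'\subset(F')^\sharp$. By (3.4), $(F')^\sharp$ is a tame Lie filtration with denominator $m_0$, and $\mu((F')^\sharp)\ge\mu(F)$. The supremum of $\mu$ is therefore the supremum of a bounded subset of $\frac\epsilon{m_0}\Z$. This proves the claim.

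Let $F$ be maximal for $\mu$, with denominator $m$. Then $F\subset F^\sharp$ and $\mu(F^\sharp)=\mu(F)$. So $\dim F^\sharp_s/F_s$ is negligible, and $(F^\sharp)^\sharp=F^\sharp$. Replacing $F$ by $F^\sharp$, we may assume $F=F^\sharp$.

Let $A$ be a nonzero abelian graded ideal of $G$ stable under $\fn^+$. Let $a\in F_t$ represent a nonzero element of $A_t$. The rank of $\ad a:F_s\to L/F_{s+t-1/m}$ is at most $\dim A_{s+t}$. Since $a\notin F^\sharp_{t-1/m}$, we have $e(A)>0$.

Refine $F$ by letting $F_{s-1/(2m)}$ be the inverse image of $A_s$ in $F_s$. As $A$ is an abelian $\fn^+$-stable ideal, this is a tame Lie filtration with denominator $2m$. Its volume is $\mu(F)+e(A)/(2m)$, which contradicts maximality. \qed

\section{The Leading Term}

Fix $F$ and $G$ as in Proposition 3.2. Let $I$ be a minimal nonzero graded ideal of $G$ stable under $\fn^+$. It is not abelian. The Lie algebra ${\cal G}=\fn^+\ltimes\prod_sG_s$ is linearly compact. Passing to terms of lowest degree shows that ${\cal G}$ satisfies the descending chain condition on closed ideals, and that $\wh I=\prod_sI_s$ is a minimal closed ideal.

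We use the Cartan--Guillemin theorem ([C, G]; see also [BDK]). It states that a nonabelian minimal closed ideal of such an algebra has the form $\wh X\,\wh\ot\,\C[[y_1,\dots,y_l]]$, and that the vector fields induced by ${\cal G}$ on the centroid $\C[[y]]$ are {\it transitive}, that is, span the tangent space at the origin. Here $\wh X$ is the formal completion of $X$, which is either finite dimensional and simple, or one of
$$W_n\ (n\ge1),\quad S_n\ (n\ge3),\quad H_{2n}\ (n\ge1),\quad K_{2n+1}\ (n\ge1).$$

The group of continuous automorphisms of $\wh I$ is an extension of $R\times GL_l$ by a pro-unipotent group, where $R$ is ${\rm Aut}\,X$, $GL_n$ or the conformal symplectic group (see [R] for $\wh X$). So the torus defining the grading is conjugate into the diagonal torus, and we may assume that all coordinates are homogeneous. Their degrees are positive, because the grading is bounded below and has finite-dimensional components. Thus
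\begin{equation}
I=X\ot\cO,\qquad \cO=\C[y_1,\dots,y_l].
\end{equation}

Let $\fs=\fs\ot1\subset I$ be the following semisimple subalgebra. If $X$ is finite dimensional, $\fs=X$. If $X$ is $W_n$ or $S_n$, then $\fs=\mathfrak{sl}_n$. If $X$ is $H_{2n}$ or $K_{2n+1}$, then $\fs=\mathfrak{sp}_{2n}$. Since $\fs$ acts trivially on $G/I$, the $\fs$-module $G$ is a sum of finite-dimensional modules, and $G=I+G^\fs$.

\stm{Lemma 4.1}{We can identify the vector spaces $L$ and $G$, and choose a new grading of $G$, bounded below and with finite-dimensional components, so that the following hold.

(1) The bracket of $L$ is that of $G$ plus terms of lower degree. The two brackets agree on $\fs\times L$.

(2) The grading of $X$ is trivial if $\dim X<\infty$, and is otherwise a positive multiple of the standard one. The $y_i$ have positive degrees.

(3) Let $\fd$ be the Lie algebra of derivations of $L$ that kill $\fs$ and lower the degree. The leading terms of its elements induce a transitive set of vector fields on $\cO$.}

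\pf Choose a filtered linear lift $\fs\to L$. The leading term of its failure to be a homomorphism is a $2$-cocycle with values in $G$. As $H^2(\fs,G)=0$, we can correct the lift and lower the degree of the error. The process stops because $F$ is bounded below. In the same way, $H^1(\fs,{\rm Hom}(M,G))=0$ allows us to lift each simple graded $\fs$-submodule $M\subset G$. This gives (1) for the old grading.

A homogeneous vector field that does not vanish at the origin has negative degree. Each homogeneous element of ${\cal G}$ of negative degree $-j$ is induced by a derivation $\delta\in\fn+\ad L$ of degree at most $-j$. As $H^1(\fs,G)=0$, there is $b\in[\fs,G]\subset I$ of degree at most $-j$ such that $\delta-\ad b$ kills $\fs$. Elements of $I$ act trivially on the centroid. This gives (3) for the old grading.

The degree derivation of $X$ is $\ad h_0+\nu D$, where $h_0\in\fs$ is rational and diagonal, and $D$ is the standard degree derivation (zero if $\dim X<\infty$). We have $\nu>0$, since it is an average of degrees of coordinates. Subtract $\ad h_0$ from the degree derivation of $G$. This gives (2). It changes neither the grading of $G^\fs$ nor the degree of any $\fs$-equivariant map, so the other assertions remain true. \qed

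\stm{Lemma 4.2}{Let $\ft$ be a space of degree-lowering derivations of $L$. If $\ft A=A$ for some nonzero subspace $A$, then $\ft L=L$.}

\pf Take $A$ to be the largest such subspace. The formula $[\delta a,b]=\delta[a,b]-[a,\delta b]$ and induction on the degree of $b$ give $[A,L]=\ft[A,L]$. So $[A,L]\subset A$, and $A=L$. \qed

Call a unital filtered algebra, not necessarily associative, {\it almost polynomial} if its graded algebra is a polynomial ring with finitely many generators of positive degree. In such an algebra only scalars have inverses.

Suppose that $\fd$ acts on an almost polynomial algebra $\cA$ by degree-lowering derivations with transitive leading terms. A derivation is determined by its values on generators, so $\fd$ acts through a finite-dimensional Lie algebra. The leading term of an invariant element is constant. Hence
\begin{equation}
\cA^\fd=\C,\quad\mbox{and every nonzero $\fd$-submodule of $\cA$ contains $1$.}
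\end{equation}

The induction in the next lemma is modelled on the one used for nilpotent enveloping algebras [D, \S4.7].

\stm{Lemma 4.3}{Let $A$ be a unital associative (respectively Poisson) algebra. Let a finite-dimensional Lie algebra $\mathfrak a$ act on $A$ by locally nilpotent derivations, with $A^{\mathfrak a}=\C$. Then $A\cong\Wy_m\ot Z$ (respectively $P_m\ot Z$), where $m\ge0$ and the center $Z$ is a polynomial ring.}

\pf We write the associative case; the Poisson case is the same with $\{\,,\}$ in place of $[\,,]$. We use induction on $\dim\mathfrak a$, and may assume $A\ne\C$. Choose $y\notin\C$ with $\mathfrak ay\subset\C$, and $\ptl\in\mathfrak a$ with $\ptl y=1$. The annihilator $\mathfrak a'$ of $y$ is an ideal of codimension one.

The centralizer $C$ of $y$ is $\mathfrak a$-stable, and $C=C^\ptl\ot\C[y]$ by Taylor's formula. So $\mathfrak a'$ acts on $C/yC\cong C^\ptl$. Let $a\in C^\ptl$ be invariant modulo $yC$, and let $\xi\in\mathfrak a'$. Then $\ptl^j\xi a=((\ad\ptl)^j\xi)a\in yC$ for all $j$. Hence $\xi a=0$, and $a\in\C$. By induction $C=\Wy_m\ot Z[y]$. We are done if $C=A$.

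Otherwise $\ad y$ is a nonzero $\mathfrak a$-endomorphism of $A$. It kills the socle, so it is locally nilpotent. Its image contains $1$, say $[y,x]=1$. Then $A=\bigoplus_iCx^i$, $[x,C]\subset C$ and $\mathfrak ax\subset C$. Every derivation $\Wy_m\to\Wy_m\ot Z[y]$ is inner, so after changing $x$ by an element of $C$ we have $[x,\Wy_m]=0$. On the center $Z[y]$ of $C$, the derivation $\ad x$ commutes with $\mathfrak a$, so it too is locally nilpotent. Therefore $Z[y]=Z'[y]$, where $Z'\cong Z$ commutes with $x$. Thus $A=\Wy_{m+1}\ot Z'$. \qed

\section{Matrix Type}

\stm{Theorem 5.1}{If $X$ is finite dimensional, then $L\cong M_r(\Wy_m)/\C$ for some $r\ge2$, $m\ge1$.}

\pf We have $L=(\fs\ot\cA)\oplus L^\fs$, where $\cA=\cO$ as a vector space. As $L$ is simple, it is generated by $\fs\ot\cA$. So it is graded by the root system of $\fs$, and only adjoint and trivial components occur.

In this situation the recognition theorems [T, BM, BZ] say the following. The bracket induces a unital product on $\cA$. It is Jordan in type $A_1$, alternative in type $A_2$, associative in type $A_k$ for $k\ge3$, and commutative and associative in the other types. The algebra $\cA$ determines $L$ up to central extensions, and its proper ideals generate proper ideals of $L$.

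Here $\cA$ is simple and almost polynomial, and (4.2) holds by Lemma 4.1. Its center is a field, hence is $\C$. If $\cA=\C$, then $L=\fs$, which is excluded. So $\cA$ is infinite dimensional over its center, and $\fs=\mathfrak{sl}_r$.

A simple unital alternative algebra is associative or has dimension $8$ over its center [Kl]. So $\cA$ is associative for $r\ge3$. A simple unital Jordan algebra is special or has dimension $27$ over its center [Z1]. So $\cA$ is special for $r=2$.

{\bf Claim.} For $r=2$, the Jordan product of $\cA$ comes from a $\fd$-invariant associative product on $\cA$.

Let $U$ be the universal unital associative envelope of $\cA$ modulo its prime radical. Then $\cA\subset U$, with product $a\circ b=\frac12(ab+ba)$, and $\fd$ acts locally nilpotently on $U$. Recall that $[[a,b],c]$ and $[a,b]^2$ are Jordan polynomials.

Choose $y\in\cA\setminus\C$ with $\fd y\subset\C$. It is not central in $\cA$, so the $\fd$-module $[y,\cA]\subset U$ is nonzero. It contains a nonzero invariant $c=[y,x]$, and $c^2\in\cA^\fd=\C$. If the submodule $[c,\cA]$ of $\cA$ were nonzero, we would have $[c,a]=1$ for some $a$, and then $0=[c^2,a]=2c$. So $c$ is central in $U$. Since $U$ is semiprime, $c^2\ne0$.

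Pass to a nonzero quotient of $U$ by $c-\gamma$, where $\gamma\in\C$ and $\gamma^2=c^2$. It still contains $\cA$ and carries the action of $\fd$. After rescaling $x$, we have $[y,x]=1$. Linearizing $[y,x]^2\in\cA$ in each variable gives $[y,\cA]+[x,\cA]\subset\cA$. For $a,b\in\cA$ we then have
\begin{equation}
[a,b]=[[y\circ a,b],x]-y\circ[[a,b],x]-[[y,b]\circ a,x]\in\cA .
\end{equation}
So $\cA$ is an associative subalgebra, which proves the claim.

Lemma 4.3 now gives $\cA\cong\Wy_m$ with $m\ge1$. The simple Lie algebra with these coordinates is $M_r(\Wy_m)/\C$. \qed

\section{Witt and Special Types}

\stm{Theorem 6.1}{If $X=W_n$ with $n\ge2$, then $L$ is isomorphic to $W_n$ or $\wt S_{n+1}$. If $X=W_1$, then $L$ is isomorphic to $W_1$ or $\wt H_2$.}

\pf Let $h\in L$ be the Euler field of $X\ot1$. It has degree zero, so $\ad h$ is locally finite, and it commutes with $\fs$. Let $L=\bigoplus_{j\ge-1}L^{(j)}$ be the decomposition into generalized eigenspaces. For $j\ne0$, $\gr L^{(j)}$ is the corresponding eigenspace in $I$. Thus $L^{(-1)}=\C^n\ot\cA$ with $\gr\cA=\cO$. This subalgebra is abelian. The nilpotent part of $\ad h$ lowers degrees on $L^{(-1)}$, so it kills $\ft=\C^n\ot1$.

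Let $\pi$ be the projection onto $L^{(-1)}$, and define
\begin{equation}
\Phi:L\to\C[x]\ot L^{(-1)}=W_n\ot\cA,\qquad\Phi(a)(x)=\pi(e^{\ad x}a)\quad(x\in\ft).
\end{equation}
This is a homomorphism of $\fs\ltimes\ft$-modules. Its leading term is bijective on $I$. So $\Phi$ is onto, and its kernel $N$ is a trivial $\ft$-module contained in $L^{(0)}$.

The subspace $A=[\ft,L]$ satisfies $[\ft,A]=A$. By Lemma 4.2, $H_0(\ft,L)=0$. Hence $N$ is a quotient of $H_1(\ft,W_n\ot\cA)$. This space is zero for $n\ge2$, and has weight $-2$ for $n=1$. So $N=0$. We identify $L$ with $W_n\ot\cA$. Then $h$ is the Euler field tensored with $1$. By (6.1), the bracket is determined by its restriction to $L^{(-1)}\times L^{(0)}$.

{\it Case a}: $n\ge2$. The space ${\rm Hom}_\fs(\C^n\ot\mathfrak{gl}_n,\C^n)$ has dimension two. So there are two bilinear operations $ab$ and $a*b$ on $\cA$ with
\begin{equation}
[\xi\ot a,\eta\ot b]=\xi(\eta)\ot ab-\eta(\xi)\ot ba+(\dv\xi)\eta\ot a*b-(\dv\eta)\xi\ot b*a,
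\end{equation}
where $\xi(\eta)=\sum_i\xi_i\,\ptl\eta/\ptl x_i$. The actions of $\ft$ and $\fs$ give $1b=b1=b$. Put $\lambda b=1*b$. The nilpotent part of $\ad h$ is $1\ot n\lambda$, so $\lambda$ is a locally nilpotent derivation of the product $ab$.

The Jacobi identity for $\ptl_1\ot a,\ \ptl_1\ot b,\ x_1^2\ptl_2\ot c$ reads $a(bc)=b(ac)$. So the product is commutative and associative. The Jacobi identity for $\ptl_1\ot a,\ x_1^2\ptl_1\ot1,\ \ptl_2\ot c$ reads $(a-\lambda a)*c=a\,\lambda c$. Hence $L=W_n(\cA,\lambda)$.

{\it Case b}: $n=1$. Now the bracket has the form studied in [BN]:
$$[f\ot a,g\ot b]=fg'\ot a\circ b-f'g\ot b\circ a .$$
Write the nilpotent part of $\ad h$ as $1\ot\lambda$. Then $\lambda$ is a derivation of $\circ$, $\lambda1=0$, and $a\circ1=(1-\lambda)a$. As $L^{(-1)}$ is abelian, $a\circ(b\circ c)=b\circ(a\circ c)$. So the product $ab=((1-\lambda)^{-1}a)\circ b$ satisfies $a1=a$ and $a(bc)=b(ac)$. It is therefore commutative and associative, and $L=K_1(\cA,2\lambda)$ with $t=2x$.

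In both cases $\cA$ is almost polynomial, and Lemma 2.1(2) finishes the proof. \qed

\stm{Theorem 6.2}{If $X=S_n$ with $n\ge3$, then $L\cong S_n$.}

\pf The standard components $X_k$, $k\ge-1$, are the simple $\fs$-modules of highest weights $\omega_1+(k+1)\omega_{n-1}$. Write $L=L^\fs\oplus\bigoplus_kX_k\ot\cA_k$ and $\ft=X_{-1}\ot1$.

By Pieri's rule, $X_{-1}\ot X_k$ contains $X_{k-1}$ once if $k\ge0$. It contains no other $X_j$ and no trivial module. So $\ft$ is abelian, and it acts on $X_k\ot\cA_k$ by the usual derivatives tensored with a map $\cA_k\to\cA_{k-1}$. This map is bijective, since its leading term is. We use these maps to identify all $\cA_k$ with one space $\cA$. Then $[\ft,L]=X\ot\cA$ and $[\ft,X\ot\cA]=X\ot\cA$. By Lemma 4.2, $L=X\ot\cA$.

We next find the $\fs\ltimes\ft$-invariant bilinear maps $X\times X\to X$. It suffices to treat homogeneous ones. These extend to formal vector fields, and are determined by their values on the plane waves $ve^\alpha$, where $\alpha$ is a linear form and $\alpha(v)=0$. The value on $(ve^\alpha,we^\beta)$ has the form $c(v,w)e^{\alpha+\beta}$.

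As $SL_n$ is transitive on independent pairs $(\alpha,\beta)$, we may fix one such pair. Put $Y=\ker\alpha\cap\ker\beta$. The map
$$c:\ker\alpha\ot\ker\beta\to\ker(\alpha+\beta)$$
is equivariant for the stabilizer $SL(Y)\ltimes{\rm Hom}(\C^n/Y,Y)$. Up to a scalar, the only bilinear form invariant under the second factor is $\beta(v)\alpha(w)$. The usual bracket has $c=\beta(v)w-\alpha(w)v$. After subtracting a multiple of it, we have $\alpha(c)=0$. Then $c=\beta(v)\alpha(w)y_0$ with $y_0\in Y^{SL(Y)}$. This is zero for $n\ge4$. For $n=3$ it leaves one more operator,
\begin{equation}
B(ve^\alpha,we^\beta)=\beta(v)\alpha(w)\,(\alpha\times\beta)\,e^{\alpha+\beta}.
\end{equation}
Hence
$$[\xi\ot a,\eta\ot b]=[\xi,\eta]\ot ab+B(\xi,\eta)\ot a\diamond b$$
for two commutative operations on $\cA$, the second being absent if $n\ge4$. With the first one, $\cA$ is almost polynomial with unit $1$.

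Apply the Jacobi identity to $ue^\alpha\ot a,\ ve^\beta\ot b,\ we^{\tau\gamma}\ot c$ in general position, and expand in powers of $\tau$. For $n=3$, the vectors $\alpha\times\gamma$ and $\beta\times\gamma$ are independent. The coefficients of $\tau^4$ and then of $\tau^3$ therefore give
\begin{equation}
a\diamond(b\diamond c)=0,\qquad a(b\diamond c)=b\diamond(ac).
\end{equation}
Put $\kappa=1\diamond1$. The second identity gives $1\diamond a=a\kappa$, and the first then gives $\kappa^2=0$. So $\kappa=0$, and $b\diamond a=a(b\diamond1)=0$.

Now, for every $n\ge3$, the coefficient of $\tau^2$ gives $a(bc)=b(ac)$. So $\cA$ is commutative and associative. It is a field because $L$ is simple. Hence $\cA=\C$. \qed

\section{Hamiltonian and Contact Types}

In this section $X$ is $H_{2n}$ or $K_{2n+1}$. Let $V$ be the span of the $p_i$ and $q_i$, so that $P_n=\bigoplus_kS^kV$ and $\fs=S^2V$. As an $\fs$-module,
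$$L=\bigoplus_{k\ge0}S^kV\ot\cA_k,$$
where for $k\ge1$ the space $\cA_k$ is $\cO$ in the Hamiltonian case and $\cO[t]$ in the contact case.

The subspace $V=V\ot1$ has negative degree, and $L$ has no copy of $V$ of lower degree. So $\fd V=0$. Since $\Lambda^2V$ contains no $S^kV$ with $k\ge1$, we have
\begin{equation}
[v,v']=\{v,v'\}z\qquad(v,v'\in V)
\end{equation}
for some $z\in\cA_0$. Then $\ad z\in\fd$, so $[z,V]=0$. Also $\fd z=0$.

By equivariance, for $v\in V$ and $f\in S^kV$,
\begin{equation}
[v,f\ot a]=\{v,f\}\ot\iota_ka+vf\ot\rho_ka,
\end{equation}
where $\iota_k:\cA_k\to\cA_{k-1}$ and $\rho_k:\cA_k\to\cA_{k+1}$ commute with $\fd$. For $k\ge2$ the leading term of $\iota_k$ is the identity. We use these bijections to identify all $\cA_k$, $k\ge1$, with $\cA=\cA_2$, and we put $\iota=\iota_1$. Note that $\iota1=z$. Let $\zeta$ be the action of $\ad z$ on the spaces $\cA_k$. Applying $\ad z=[\ad p_1,\ad q_1]$ to $p_1^k\ot a$ gives
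\begin{equation}
(k+2)\iota_{k+1}\rho_k-k\rho_{k-1}\iota_k=\zeta\quad\mbox{on }\cA_k .
\end{equation}

For $f,g\in S^2V$, write the $S^2V$-component of $[f\ot a,g\ot b]$ as $\{f,g\}\ot ab$. This makes $\cA$ a commutative almost polynomial algebra, on which $\fd$ acts by derivations. Their leading terms are transitive, by Lemma 4.1 and because $\zeta$ has leading term $2\ptl_t$ in the contact case. So (4.2) holds. Put $\cB=\ker\zeta\subset\cA$, and let $V$ act on $P_n\ot\cB$ by the translations $\{v,\cdot\}$.

\stm{Lemma 7.1}{(1) If $z=0$, then $L$ is the quotient of the $\fs\ltimes V$-module $P_n\ot\cB$ by a subspace of $1\ot\cB$. The bracket lifts to a Lie bracket on $P_n\ot\cB$ invariant under $\fs$, $V$ and $\fd$.

(2) If $z\ne0$, then $\ad z$ is onto, and its kernel is the module $P_n\ot\cB$. There is $h\in L^\fs$ with $[h,v]=-v$ for all $v\in V$.}

\pf (1) Here $\cB=\cA$. By (7.3), $\iota\rho_0=0$, $3\rho_1=\rho_0\iota$, and each $\rho_k$ with $k\ge2$ is a multiple of $\rho_1$. Thus $\rho_1^2=0$.

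Suppose $\rho_1\ne0$, and let $\phi$ be its leading term. It is a homogeneous operator on a polynomial ring, and it commutes with a transitive set of vector fields. The functional $f\mapsto\phi(f)(0)$ kills some power $\mathfrak m^{r+1}$ of the ideal of the origin. So all the polynomials $[\cdots[\phi,f_0],\dots,f_r](f)$ vanish at the origin. Their span is stable under our vector fields, so it is zero. Thus $\phi$ is a nonzero differential operator with $\phi^2=0$, which is impossible.

Hence $\rho_k=0$ for $k\ge1$, and $\rho_0\iota=0$. The subspace $A=\iota\cA\oplus\bigoplus_{k\ge1}S^kV\ot\cA$ satisfies $[V,A]=A$. By Lemma 4.2, $L=[V,L]$, so $\iota$ is onto. This proves the first assertion, the kernel being the trivial module $N=1\ot\ker\iota$.

As a $V$-module, each tensor power $M$ of $P_n\ot\cB$ is a direct sum of copies of $P_n$. Since $\dim V\ge2$, we have $H_0(V,M)=H_1(V,M)=0$. So ${\rm Hom}_V(M,N)={\rm Ext}^1_V(M,N)=0$, and the bracket has a unique $V$-invariant lift. Uniqueness gives invariance under $\fs$ and $\fd$, skew-symmetry and the Jacobi identity.

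(2) The nontrivial $\fs$-components generate an ideal, so they generate $L$. As $z$ is not central, $\zeta\ne0$ on $\cA$. By (4.2), $\zeta a=1$ for some $a$. The commutator of $\zeta$ with multiplication by $a$ is then the identity. Since $\zeta$ is locally nilpotent, it follows that $\zeta\cA=\cA$. By Lemma 4.2, $\ad z$ is onto.

On $\cA_0$ we have $\zeta=2\iota\rho_0$, so $\iota$ is onto. It is injective by (4.2), since $\iota1\ne0$. Now (7.3) shows that all $\rho_k$ vanish on $\ker\zeta$, which gives the kernel. Finally, choose $h\in\cA_0$ with $\zeta h=2z$. Then $\rho_0h=1$, that is, $[v,h]=v$. \qed

The next lemma produces the associative or Poisson product. Related dichotomies, under other hypotheses, appear in [GP, F].

\stm{Lemma 7.2}{The Lie algebra $P_n\ot\cB$ is isomorphic either to $\Wy_N\ot Z$ with the commutator or to $P_N\ot Z$ with the Poisson bracket, where $N\ge n$ and $Z\subset\cB$ is a polynomial ring. If $z\ne0$, the second case holds.}

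\pf Let $\omega$ be the symplectic form on $V$. A bracket invariant under translations and under $\mathfrak{sp}_{2n}$ is given on generating series by
\begin{equation}
[e^\alpha\ot a,e^\beta\ot b]=e^{\alpha+\beta}\ot C_{\omega(\alpha,\beta)}(a,b),\qquad C_s=\sum_{k\ge0}c_ks^k\quad(\alpha,\beta\in V).
\end{equation}
Here $c_k$ is a bilinear operation on $\cB$, skew for even $k$ and symmetric for odd $k$, and $c_1(a,b)=ab$. The known actions of $z$, $V$ and $\fs$ show that the operator $T_s=C_s(1,\cdot)$ has the form
$$T_s=s+\kappa s^3/6+O(s^4),\qquad\kappa\in{\rm End}\,\cB .$$

The quantities $r=\omega(\alpha,\beta)$, $u=\omega(\alpha,\gamma)$ and $s=\omega(\beta,\gamma)$ are algebraically independent. The Jacobi identity is
\begin{equation}
C_{r+u}(a,C_s(b,c))=C_{s+u}(C_r(a,b),c)+C_{s-r}(b,C_u(a,c)).
\end{equation}
Put $a=1$. The coefficients of $r^2u$ and of $r^3$ give
\begin{equation}
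\frac{d^2}{ds^2}C_s(b,c)=\kappa\,C_s(b,c),\qquad\kappa\,C_s(b,c)=C_s(\kappa b,c).
\end{equation}
The second equation shows that $\kappa c=(\kappa1)c$. The element $\kappa1$ is $\fd$-invariant, so $\kappa$ is a scalar.

If $\kappa=\eta^2\ne0$, the first equation gives
$$C_s(a,b)=e^{\eta s}a\star b-e^{-\eta s}b\star a,\qquad a\star b=\tfrac12\big(c_0(a,b)+\eta^{-1}ab\big).$$
The coefficient of $e^{\eta(r+u+s)}$ in (7.5) says that $\star$ is associative. Its unit is $2\eta\cdot1$. So (7.4) is the commutator in the tensor product of the Moyal algebra $\Wy_n$ with $(\cB,\star)$.

If $\kappa=0$, then $C_s=c_0+sc_1$. The coefficients of $rs$, $s$ and $1$ in (7.5) say that $\cB$ is a Poisson algebra with product $c_1$ and bracket $c_0$. So (7.4) is the bracket of the Poisson algebra $P_n\ot\cB$. In both cases Lemma 4.3 gives the stated form.

Finally let $z\ne0$. On $P_n\ot\cB$, the operator $\ad h-(E-2)\ot1$ commutes with $\fs$ and $V$. So
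\begin{equation}
\ad h=(E-2)\ot1+1\ot\lambda
\end{equation}
for some $\lambda\in{\rm End}\,\cB$, and $\lambda1=0$ because $[h,\fs]=0$. As $\ad h$ is a derivation,
\begin{equation}
\lambda c_k(a,b)-c_k(\lambda a,b)-c_k(a,\lambda b)=(2k-2)c_k(a,b).
\end{equation}
For $k=3$ and $a=b=1$ this gives $\kappa=0$. \qed

\stm{Theorem 7.3}{If $z=0$, then $L$ is isomorphic to $H_{2N}$ or $\Wy_N/\C$. If $z\ne0$, then $L$ is isomorphic to $K_{2N+1}$ or $\wt H_{2N+2}$.}

\pf Let $z=0$. For a nonzero proper ideal $J$ of $Z$, the image of $P_n\ot\cB J$ would be a nonzero proper ideal of $L$. So $Z=\C$, and $L$ is a simple quotient of $P_N$ or $\Wy_N$. This proves the first assertion.

Let $z\ne0$, and put $B=\ker\ad z=P_N\ot Z$. Its unit is $z$. By (7.7) and the case $k=1$ of (7.8), $\ad h+2$ is a derivation of the commutative product of $B$. It preserves the center $Z$.

From now on $V$, $\fs$ and $E$ refer to $P_N$, and $\lambda$ is the restriction of $\ad h+2$ to $Z$. The operator $\ad h-(E-2+\lambda)$ is a $Z$-linear Poisson derivation of $B$. It is inner by the Poincar\'e lemma. After changing $h$ by an element of $B$, we therefore have
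\begin{equation}
\ad h=E-2+\lambda\quad\mbox{on }B .
\end{equation}
For $\delta\in\fd$ we have $[z,\delta h]=\delta(2z)=0$, so $\delta h\in B$. Hence $[\delta,\ad h]=\ad(\delta h)$ vanishes on $Z$. Thus $\lambda$ is a $\fd$-endomorphism of $Z$ that kills the socle $\C$, and so it is locally nilpotent.

The spaces $\ker(\ad z)^j$ exhaust $L$, and each successive quotient is isomorphic to $B$, with the eigenvalues of $h$ raised by an even nonnegative integer. So $\fs$ and $h$ act locally finitely on $L$. The generalized eigenspaces of $\ad h$ give a grading $L=\bigoplus_{j\ge-2}L^{(j)}$ with $L^{(-2)}=Z$.

The space $P_N[t]\ot Z$, with $v$ acting as $\{v,\cdot\}+v\ptl_t$ and $z$ as $2\ptl_t$, is the graded module coinduced from $Z$ to the Heisenberg algebra $V\oplus\C z$. As in (6.1), the projection onto $L^{(-2)}$ gives a map $L\to P_N[t]\ot Z$ that commutes with $V$, $z$ and $\fs$. It is the identity on $B$. Since $z$ acts surjectively and locally nilpotently on both sides, it is bijective. It sends $h$ to $t\ot1$.

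The bracket is determined by its components $L^{(-1)}\times L^{(-1)}\to Z$ and $L^{(-2)}\times L^{(0)}\to Z$. The first is known from $B$. By $\fs$-invariance the second is given by one bilinear operation $\circ$ on $Z$. Hence
\begin{equation}
\begin{split}
[f\ot a,g\ot b]={}&\big(\{f,g\}-(Ef)g_t+f_t(Eg)\big)\ot ab\\
&+2fg_t\ot a\circ b-2f_tg\ot b\circ a,
\end{split}
\end{equation}
because the right side is invariant under $V\oplus\C z$ and has the same two components. By (7.9), $2\,b\circ1=2b-\lambda b$. The operators $\ad(1\ot b)$ and $\ad(p_1\ot a)$ commute. Applying them to $tq_1\ot1$ gives $b\circ a=a(b\circ1)$. So (7.10) is the bracket (2.2), and Lemma 2.1(2) applies. \qed

\noindent{\it Proof of the Main Theorem.} The listed algebras satisfy the hypothesis by Lemma 2.1(1). Conversely, Lemma 2.2 and Proposition 3.2 lead to (4.1), and Theorems 5.1, 6.1, 6.2 and 7.3 cover every $X$. \qed

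\noindent{\it Proof of Corollary 1.1.} The module $\C[x_1,\dots,x_d]\ot\C^r$ over $\C[\ptl_1,\dots,\ptl_d]$ is Artinian. So $M/N$ has a finite-dimensional socle, and the Main Theorem applies. \qed

\noindent{\it Proof of Corollary 1.2.} The derivation $\ad\ptl_x$ of $W_1$ has the required property. Conversely, if $\dim\fn=1$, then $\dim L_j\le(j+1)\dim L_0$. So the algebra (4.1) has at most linear growth. If $X$ were finite dimensional, the algebra $\cA\cong\Wy_m$ of Section 5 would have at most linear growth, which is false. Hence $X=W_1$ and $\cO=\C$. The proof of Theorem 6.1 then gives $L\cong W_1$. \qed

\section*{References}
\begin{description}
\item[{[A]}] W.~Arveson, Quantization and the uniqueness of invariant structures, Comm. Math. Phys. {\bf89} (1983), 77--102.

\item[{[BDK]}] B.~Bakalov, A.~D'Andrea and V.~G.~Kac, Theory of finite pseudoalgebras, Adv. Math. {\bf162} (2001), 1--140.

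\item[{[BM]}] S.~Berman and R.~V.~Moody, Lie algebras graded by finite root systems and the intersection matrix algebras of Slodowy, Invent. Math. {\bf108} (1992), 323--347.

\item[{[BN]}] A.~A.~Balinskii and S.~P.~Novikov, Poisson brackets of hydrodynamic type, Frobenius algebras and Lie algebras, Soviet Math. Dokl. {\bf32} (1985), 228--231.

\item[{[BZ]}] G.~Benkart and E.~Zelmanov, Lie algebras graded by finite root systems and intersection matrix algebras, Invent. Math. {\bf126} (1996), 1--45.

\item[{[C]}] \'E.~Cartan, Les groupes de transformations continus, infinis, simples, Ann. Sci. \'Ecole Norm. Sup. {\bf26} (1909), 93--161.

\item[{[D]}] J.~Dixmier, {\it Enveloping Algebras}, Amer. Math. Soc., 1996.

\item[{[F]}] P.~Fletcher, The uniqueness of the Moyal algebra, Phys. Lett. B {\bf248} (1990), 323--328.

\item[{[G]}] V.~Guillemin, A Jordan--H\"older decomposition for a certain class of infinite dimensional Lie algebras, J. Differential Geom. {\bf2} (1968), 313--345.

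\item[{[GP]}] E.~Grgin and A.~Petersen, Algebraic implications of composability of physical systems, Comm. Math. Phys. {\bf50} (1976), 177--188.

\item[{[H]}] I.~N.~Herstein, {\it Topics in Ring Theory}, Univ. of Chicago Press, 1969.

\item[{[K]}] V.~G.~Kac, Simple irreducible graded Lie algebras of finite growth, Math. USSR-Izv. {\bf2} (1968), 1271--1311.

\item[{[Kl]}] E.~Kleinfeld, Simple alternative rings, Ann. of Math. {\bf58} (1953), 544--547.

\item[{[L]}] S.~G.~Langton, Valuative criteria for families of vector bundles on algebraic varieties, Ann. of Math. {\bf101} (1975), 88--110.

\item[{[M1]}] O.~Mathieu, Classification of simple graded Lie algebras of finite growth, Invent. Math. {\bf108} (1992), 455--519.

\item[{[M2]}] O.~Mathieu, On simple Lie algebras of GK-dimension one, arXiv:2612.48864.

\item[{[R]}] A.~N.~Rudakov, Groups of automorphisms of infinite-dimensional simple Lie algebras, Math. USSR-Izv. {\bf3} (1969), 707--722.

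\item[{[S]}] Y.~Su, Poisson brackets and structure of nongraded Hamiltonian Lie algebras related to locally-finite derivations, Canad. J. Math. {\bf55} (2003), 856--896.

\item[{[SXZ]}] Y.~Su, X.~Xu and H.~Zhang, Derivation-simple algebras and the structures of Lie algebras of Witt type, J. Algebra {\bf233} (2000), 642--662.

\item[{[SZ]}] Y.~Su and K.~Zhao, Simple algebras of Weyl type, Sci. China Ser. A {\bf44} (2001), 419--426.

\item[{[T]}] J.~Tits, Une classe d'alg\`ebres de Lie en relation avec les alg\`ebres de Jordan, Indag. Math. {\bf24} (1962), 530--535.

\item[{[X]}] X.~Xu, New generalized simple Lie algebras of Cartan type over a field with characteristic 0, J. Algebra {\bf224} (2000), 23--58.

\item[{[Z1]}] E.~I.~Zelmanov, Prime Jordan algebras II, Siberian Math. J. {\bf24} (1983), 73--85.

\item[{[Z2]}] E.~I.~Zelmanov, On a class of local translation invariant Lie algebras, Soviet Math. Dokl. {\bf35} (1987), 216--218.
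\end{description}
\end{document}
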